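\documentclass[reqno,12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\PP}{\mathbf P}
\newcommand{\IP}{(\mathbf I-\mathbf P)}
\newcommand{\sm}{\sqrt{\mu_0}}
\newcommand{\np}{\nabla_{\parallel}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bT}{\mathbf T}
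\newcommand{\bA}{\mathbf A}
\newcommand{\bK}{\mathbf K}
\newcommand{\tn}{|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Prandtl's boundary layer from the Boltzmann equation for general analytic flows and arbitrary scalings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Euler--Prandtl approximation from the hard-sphere Boltzmann equation in a half-space with diffuse reflection. The fluid data are analytic, and need not be small, monotone or close to a shear flow. The Mach number $\eps$ and the inverse Reynolds number $\kappa$ tend to zero with no relation between them. We construct nonnegative solutions which converge in $L^2$ and uniformly up to the wall, at the rate $\eps+\sqrt\kappa$ for positive times. The proof rests on an approximate solution with error $e^{-c/\kappa}$, built in complex time, and on a stability estimate which is uniform in $\eps$.
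\end{abstract}

\tableofcontents

\section{Introduction}
We study the Boltzmann equation
\begin{equation}\label{BE}
\pt_tF+\frac1\eps\,\xi\cdot\nabla_xF=\frac1{\kappa\eps^2}Q(F,F),\qquad x=(x_\parallel,x_3)\in\Omega=\mathbb T^2\times\R_+,\quad \xi\in\R^3,
\end{equation}
with diffuse reflection at the wall,
\begin{equation}\label{BC}
F(t,x,\xi)=\sqrt{2\pi}\,\mu_0(\xi)\int_{\tilde\xi_3<0}F(t,x,\tilde\xi)|\tilde\xi_3|\,d\tilde\xi\qquad(x_3=0,\ \xi_3>0).
\end{equation}
Here $\mathbb T=\R/2\pi\mathbb Z$, $\mu_0=(2\pi)^{-3/2}e^{-|\xi|^2/2}$, and $Q=Q_+-Q_-$ is the symmetric bilinear hard-sphere operator determined by
\[
Q(F,F)=\int_{\R^3\times\mathbb S^2}|(\xi-\xi_\star)\cdot\omega|\,\{F(\xi')F(\xi_\star')-F(\xi)F(\xi_\star)\}\,d\omega\,d\xi_\star,
\]
where $\xi'=\xi-((\xi-\xi_\star)\cdot\omega)\omega$ and $\xi'_\star=\xi+\xi_\star-\xi'$. The Mach number is $\eps$, the Knudsen number is $\eps\kappa$, and the Reynolds number is $1/\kappa$.

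As $\eps,\kappa\to0$, the gas should follow the incompressible Euler equations \cite{BGL}. Without boundaries this was proved by Hilbert expansion in \cite{DEL} and by relative entropy in \cite{SR}. It is also known for specular reflection \cite{HWWX} and for a vanishing accommodation coefficient \cite{BGP}. In these cases the wall does not affect the velocity at leading order. Under \eqref{BC} the gas sticks to the wall, and a nonlinear layer of thickness $\sqrt\kappa$ is expected on top of the Knudsen layer of thickness $\eps\kappa$.

The corresponding problem in fluid mechanics is the inviscid limit with the no-slip condition. Sammartino and Caflisch \cite{SC} justified Prandtl's expansion for analytic data, and Maekawa \cite{Mae} did so for vorticity supported away from the wall. The analytic compressible case is treated in \cite{WWZ}. In Sobolev spaces the Prandtl equations are linearly ill-posed \cite{GVD} and the expansion can fail \cite{Gre}. Analytic data are therefore the natural general class.

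For \eqref{BE}--\eqref{BC}, Jang and Kim \cite{JK} obtained the Euler limit for analytic data by comparison with an exact Navier--Stokes solution; see also \cite{CJK}. Their Mach number is exponentially small in a power of the Reynolds number. Kim and Nguyen \cite{KN} gave the first direct derivation of the Prandtl layer. Their flow is a shear flow up to $O(\sqrt\kappa)$ and is analytic in time, their scaling is $\eps\sim\kappa^N$ with $N$ large, and the convergence is in $L^2$. Jiang, Wang, Wu and Zhang \cite{JWWZ} removed the time analyticity and allowed Maxwell boundary conditions and general cutoff kernels. They work out the case $\eps=\kappa$ and outline the other power laws. Their leading flow is again a shear flow, for which the Prandtl equations reduce to the heat equation.

The aim of this paper is to remove both the shear assumption and the relation between $\eps$ and $\kappa$. The outer flow solves
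\begin{equation}\label{Euler}
\pt_tu^E+u^E\cdot\nabla u^E+\nabla P=0,\qquad \dv u^E=0,\qquad u^E_3|_{x_3=0}=0.
\end{equation}
Let $\bar u=u^E_\parallel|_{x_3=0}$. The Prandtl corrector $v(t,x_\parallel,z)\in\R^2$ vanishes as $z\to\infty$ and solves
\begin{equation}\label{Prandtl}
\begin{gathered}
\pt_tv+(\bar u+v)\cdot\np v+v\cdot\np\bar u+\mathcal W\pt_zv=\eta_0\pt_z^2v,\\
\mathcal W=-\int_0^z\np\cdot(\bar u+v)\,dz',\qquad v|_{z=0}=-\bar u,
\end{gathered}
\end{equation}
with the viscosity $\eta_0>0$ defined in \eqref{eta}. We assume that the real initial data satisfy the following, for some $\rho_*>0$.
\begin{itemize}
\item[(A)] The field $u^E_0$ is divergence free and tangent to the wall. It extends holomorphically to the complex $\rho_*$-neighborhood of $\Omega$, where $|u_0^E|\le C\la x_3\ra^{-1}$. The corrector $v_0$ extends holomorphically to $|\im x_\parallel|<\rho_*$, $|\arg z|<\rho_*$, where $|v_0|+|\pt_zv_0|\le C\la z\ra^{-3}$. Finally, $v_0|_{z=0}=-\bar u_0$.
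\end{itemize}
Set
\[
U^0=u^E(t,x)+\big(v(t,x_\parallel,x_3/\sqrt\kappa),0\big),\qquad \mu=\mu_0(\xi-\eps U^0),
\]
and let
\[
\|G\|_{\mathbb H}=\big\|e^{3|\xi|^2/8}G\big\|_{L^\infty(\Omega\times\R^3)}+\big\|G/\sm\big\|_{L^2(\Omega\times\R^3)}.
\]
Solutions of \eqref{BE} are understood along almost every characteristic.

\begin{theorem}\label{main}
Assume \textup{(A)}. There is $T>0$ such that \eqref{Euler}--\eqref{Prandtl} have an analytic solution on $[0,2T]$ with these data, and the following hold.
\begin{itemize}
\item[\textup{(i)}] For each $\tau\in(0,T/2]$ there are $\eps_\tau,C_\tau>0$ such that, for all $\eps,\kappa\in(0,\eps_\tau]$, the problem \eqref{BE}--\eqref{BC} has a solution $F\ge0$ on $[\tau,T+\tau]$ with
\[
\sup_{\tau\le t\le T+\tau}\frac1\eps\|F(t)-\mu(t)\|_{\mathbb H}\le C_\tau(\eps+\sqrt\kappa).
\]
\item[\textup{(ii)}] For all sufficiently small $\eps,\kappa>0$, it has a solution $F^{\eps,\kappa}\ge0$ on $[0,T]$ such that
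\[
\lim_{(\eps,\kappa)\to(0,0)}\ \sup_{0\le t\le T}\frac1\eps\|F^{\eps,\kappa}(t)-\mu(t)\|_{\mathbb H}=0.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The layer has size $\kappa^{1/4}$ in $L^2$, so convergence in $L^2$ without a rate does not detect it. Theorem \ref{main} does, since $\eps^{-1}\int\xi F\,d\xi-U^0\to0$ uniformly on $\Omega$. The norm $\|G/\sqrt\mu\|_{L^2}$ of \cite{KN} is bounded by $C\|G\|_{\mathbb H}$. Indeed $|U^0|\lesssim\la x_3\ra^{-3/4}$, so $\mu_0/\mu$ is bounded for $|\xi|\le\la x_3\ra^{3/4}$, and the pointwise part of the norm controls the remaining region. If $(u^E,v)$ is analytic in time at $t=0$, as assumed in \cite{KN}, the proof can be started at a negative time, and the rate in (i) holds from $t=0$.
\end{remark}

\begin{remark}
The kinetic initial data are well prepared. They are produced by the construction, and we do not solve the problem with $F(0)=\mu(0)$ exactly. We require analyticity in the normal variable, so the shear results of \cite{KN,JWWZ} with Sobolev profiles are not special cases. We identify only the leading term of Prandtl's expansion.
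\end{remark}

\subsection*{Ideas of the proof}
In \cite{KN,JWWZ} the remainder is estimated in tangentially analytic norms, and the shear structure keeps the commutators with the local Maxwellian small. We estimate the remainder in Sobolev norms instead, and accept a growth $e^{\gamma_0t/\kappa}$. Analyticity is used only to make the approximate solution accurate to order $e^{-c/\kappa}$. This trade is known in analytic WKB theory \cite{Ger}. The approximation comes from $O(1/\kappa)$ corrections on shrinking complex domains, in the manner of Neishtadt's averaging \cite{Nei}.

Each correction solves a constant-coefficient problem made of an acoustic system, three heat equations and a Knudsen layer. Convection is a perturbation for short times. As in \cite{SC,KN}, the mass equation turns $u_3/x_3$ into a tangential derivative. The central estimate, Proposition \ref{solver}, shows that shrinking the domain by $1/\Lambda$ makes all other couplings of size $\eps+(\kappa\Lambda)^{1/2}$. Thus $\Lambda\sim1/\kappa$ is allowed.

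Acoustic waves oscillate at frequency $1/\eps$, which would destroy analyticity in time. We therefore integrate the acoustic system from the top and bottom vertices of a rhombus in the complex $t$-plane, where it behaves like an elliptic equation. For singularly perturbed ordinary differential equations this device is classical \cite{Was}. Here it removes the need for an upper bound on $\eps$ in terms of $\kappa$.

A lower bound on $\eps$ is not needed either, because our stability estimate loses powers of $\kappa$ only. It combines Guo's $L^2$--$L^\infty$ method \cite{Guo} with a truncated version of the local Maxwellian weight of \cite{Caf,DEL}. The weight makes $\gamma_0$ arbitrarily small, so that $T$ does not depend on $\tau$. Positivity is obtained by adding a tiny positive source before time $\tau$.

\section{Analysis of the Euler and Prandtl equations}
Throughout, we write
\[
\delta=\sqrt\kappa,\qquad h=\eps\kappa,\qquad D=\delta\pt_3 .
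\]
Constants never depend on $\eps$ or $\kappa$. Until $T$ is fixed in Section \ref{s:iter}, a dependence on $T$ is shown by a subscript.

\subsection{Analytic norms}
Let $\varphi(x)=1-e^{-x}$, $Z=\varphi(x_3)\pt_3$ and $X_w(x)=x+w\varphi(x)$. Denote by $f_k(x_3)$, $k\in\mathbb Z^2$, the Fourier coefficients of $f$. For small $\rho\ge0$ set
\[
\|f\|_\rho=\sum_ke^{\rho|k|}\sup_{|w|\le\rho}\big\|\la x_3\ra^{3/4}f_k\circ X_w\big\|_{L^\infty(\R_+)}.
\]
Here $w\mapsto f_k\circ X_w$, which is defined for real $w$, is required to extend holomorphically to the disc. For functions on the wall we omit the variable $x_3$. This is an algebra norm. Since $\pt_w(f\circ X_w)=\varphi\,(\pt_3f)\circ X_w$ and $|\varphi\circ X_w|\approx\varphi$, we have
\begin{equation}\label{basic}
\|(\np,Z)f\|_\rho\lesssim\frac{\|f\|_{\rho'}}{\rho'-\rho},\qquad
\|f/\varphi\|_\rho\lesssim\|f\|_\rho+\|\pt_3f\|_\rho\quad\text{if }f|_{x_3=0}=0.
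\end{equation}

Consider an integral operator on $\R_+$ with kernel $\cG(x\mp x')$. For real $w,w'$, it maps $f\circ X_{w'}$ to the composition of the image with $X_w$ through the kernel
\begin{equation}\label{kernel}
\cG\big(X_w(x)\mp X_{w'}(x')\big)X_{w'}'(x').
\end{equation}
To estimate the operator, we bound \eqref{kernel} for complex $w$ and $w'=sw$, with a convenient $s\in[0,1]$. Unless we say otherwise, $w'=w$. All our kernels are dominated by superpositions of Gaussians, and the weight is then harmless because
\begin{equation}\label{A1}
\sup_{y>0}\int_\R y^{-1/2}e^{-|x-x'|^2/y}\la x'\ra^{-3/4}dx'\lesssim\la x\ra^{-3/4}.
\end{equation}

We extend scalars and tangential components evenly to $x_3<0$, and normal components oddly. The Leray decomposition is $E=E^s+E^g$, where $E^g=\nabla\Delta^{-1}\dv E$ for $k\ne0$ and $E^g=(0,0,E_3)$ for $k=0$. Apart from the identity, its kernels are bounded multiples of $|k|e^{-|k||x|}$ and $\operatorname{sgn}(x)|k|e^{-|k||x|}$. Hence
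\[
\|E^s\|_\rho+\|E^g\|_\rho\lesssim\|E\|_\rho,\qquad \dv E^s=0,\qquad E^s_3|_{x_3=0}=0.
\]
The bound also holds with derivatives, because $\pt_3E^g_\parallel=\np E_3^g$ and $\dv E^g=\dv E$.

Fluid variables are grouped as $V=(V_0,\dots,V_4)=(p,u,\theta)$. Boundary data $b=(b_\parallel,b_3,b_4)$ are lifted to $\cL b=(0,u,\theta)$ as follows. For $k=0$, let $(u,\theta)=be^{-x_3}$. For $k\ne0$, let
\[
u=\Big((b_\parallel,b_3)+x_3(|k|b_3-ik\cdot b_\parallel)\big(-ik/|k|,1\big)\Big)e^{-|k|x_3},\qquad\theta=b_4e^{-|k|x_3}.
\]
Then $(u,\theta)=b$ on the wall, and
\begin{equation}\label{lift}
\|\cL b\|_\rho\lesssim\|b\|_\rho,\qquad\|\nabla\cL b\|_\rho\lesssim\|(b,\np b)\|_\rho,\qquad\dv u=-(b_3)_{k=0}\,e^{-x_3}.
\end{equation}

\subsection{The Euler and Prandtl solutions in complex time}
Once $v$ is known, we put $v_3=\int_z^\infty\np\cdot v\,dz'$ and define $U$ by
\[
(0,U,0)=\big(0,\ U^0+\delta v_3(t,x_\parallel,x_3/\delta)e_3,\ 0\big)-\cL(0,\delta v_3|_{z=0},0).
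\]
Since $v_3$ has zero tangential mean, $\dv U=0$. Also $U|_{x_3=0}=0$.

\begin{proposition}\label{EP}
Assume \textup{(A)}. There are small $\rho_0,T_0>0$ and a solution of \eqref{Euler}--\eqref{Prandtl} which is holomorphic in $\Sigma=\{0<|t|<T_0,\ |\arg t|<\arctan2\}$, such that
\begin{equation}\label{U1}
\|(U,\np U,ZU,\pt_3U_3)\|_{5\rho_0}+\delta^{-1}\|U-U^0\|_{5\rho_0}\le C_0\qquad\text{on }\Sigma.
\end{equation}
On each compact subset of $\Sigma$,
\begin{equation}\label{U2}
\|(P,\nabla P,DU,D^2U_\parallel)\|_{5\rho_0}+\delta^{-1}\big\|\pt_tU+U\cdot\nabla U+\nabla P-\eta_0(D^2U_\parallel,0)\big\|_{5\rho_0}\le C.
\end{equation}
Moreover $t\mapsto\la x_3\ra^{3/4}U^0(t)\in L^\infty(\Omega)$ is continuous on $[0,T_0)$, uniformly in $\kappa\le1$.
\end{proposition}

\begin{proof}
For \eqref{Euler} we apply Lemma \ref{CK} to divergence-free tangent fields, with
\[
A=0,\qquad\mathcal F(u)=-(u\cdot\nabla u)^s,\qquad|u|_\rho=\sum_{|\alpha|\le3}\|\pt_x^\alpha u\|_\rho,\qquad\cZ=(\np,Z).
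\]
In $\pt^\alpha(u\cdot\nabla u)$, the only term with four derivatives on one factor is $u_\parallel\cdot\np\pt^\alpha u+(u_3/\varphi)Z\pt^\alpha u$. So the hypothesis of the lemma follows from \eqref{basic}. As $A=0$, the solution is holomorphic in a disc about $t=0$. The pressure is given by $\nabla P=-(u^E\cdot\nabla u^E)^g$, and its mean mode is the mean of $-(u_3^E)^2$.

For \eqref{Prandtl} we take $v+\bar ue^{-z}$ as the unknown, and $A=\eta_0\pt_z^2$ with the Dirichlet condition. Let $\cZ=(\np,z\pt_z)$ and
\[
\|v\|'_\rho=\sum_ke^{\rho|k|}\sup_{|w|\le\rho,\ z>0}\la z\ra^3|v_k((1+w)z)|,\qquad|v|_\rho=\|(v,\cZ v)\|'_\rho .
\]
For $|\arg t|<\arctan4$, the heat kernel remains dominated by a Gaussian when both of its arguments are multiplied by $1+w$. Also $z\pt_ze^{tA}=e^{tA}z\pt_z-2tAe^{tA}$. Thus $e^{tA}$ is bounded for $|\cdot|_\rho$ when $|t|\le1$. Write $\mathcal W\pt_zv=(\mathcal W/z)\,z\pt_zv$. The factor $\mathcal W/z$ is an average of $-\np\cdot(\bar u+v)$ along a ray, and this averaging commutes with $\cZ$. So Lemma \ref{CK} applies again.

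After we reduce the radius, all derivatives $\cZ^jv$ are bounded. For real $t$, the Duhamel integral is $O(t)$, and $e^{tA}$ is continuous at $t=0$ on Lipschitz data vanishing at $z=0$. This gives the continuity statement. Since $X_w(x_3)=(1+w')x_3$ with $|w'|\le|w|$, the norm $\|\cdot\|_\rho$ of a function of $x_3/\delta$ is controlled by its norm $\|\cdot\|'_\rho$. Here the weight $\la z\ra^{3/4}$ would suffice. This proves \eqref{U1}.

On compact subsets of $\Sigma$, Cauchy's estimate bounds $\pt_tv$. The equation then bounds $\pt_z^2v$, and interpolation bounds $\pt_zv$. It remains to estimate the residual. After \eqref{Euler} and \eqref{Prandtl} are subtracted, the terms without an explicit factor $\delta$ are
\[
(u^E_\parallel-\bar u)\cdot\np v,\quad v\cdot\np(u^E_\parallel-\bar u),\quad v\cdot\np u^E_3,\quad U_3\np\cdot v,\quad(U_3/\delta-\mathcal W)\pt_zv.
\]
Taylor's formula along the curves $X_w(\R_+)$ shows that $u^E_\parallel-\bar u$, $u_3^E$ and $U_3$ are $O(\delta z)$, and that $U_3/\delta-\mathcal W=O(\delta z\la z\ra)$. The same holds for their tangential derivatives. Since $v$ and $\cZ v$ are $O(\la z\ra^{-3})$, each of the five terms is $O(\delta\la z\ra^{-2})$.
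\end{proof}

\subsection{Complex domains and the heat equation}
Let $0<T<\min\{T_0/3,1\}$ and $\frac12\le a\le1$. Writing $t=T(t_1+it_2)$, define
\[
d_a(t,\rho)=\min\Big\{a-|t_1-1|-\frac{|t_2|}2,\ \ a+4-t_1-\frac\rho{\rho_0}\Big\},\qquad\cD_a=\{(t,\rho):\rho\ge0,\ d_a>0\}.
\]
On $\cD_a$ we have $\rho<5\rho_0$. The time $t$ ranges over a rhombus in $\Sigma$, with left vertex $t_0=(1-a)T$ and top and bottom vertices $t_\pm=(1\pm2ia)T$. For $f$ holomorphic in $t$ and $\beta\ge0$, let
\[
[f]_\beta=[f]_{\beta,a}=\sup_{\cD_a}d_a^\beta\,\|f(t)\|_\rho .
\]
Constants will not depend on $a$. Cauchy's estimates and the identity $d_{a-1/\Lambda}=d_a-1/\Lambda$ give
\begin{equation}\label{cauchy}
[(T\pt_t,\np,Z)f]_{\beta+1}\lesssim[f]_\beta,\qquad[f]_{\beta',a-1/\Lambda}\le\Lambda^{\beta-\beta'}[f]_{\beta,a}\quad(0\le\beta'\le\beta).
\end{equation}

Fix $(t,\rho)\in\cD_a$ and let $d=d_a(t,\rho)$. We join $t$ to $t_0$ by moving in the direction $-1-3i\operatorname{sgn}t_2$ as far as the real axis, and then along that axis. Parametrize the points $s$ of this path by $\ell=\re(t-s)/T\in[0,\ell_*]$. The first entry of $d_a$ grows at a rate at least $1/2$ on the first segment. The second entry grows at rate $1$ throughout. Therefore $d\le\ell_*$ and
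\begin{equation}\label{path}
d_a(s,\rho)\gtrsim\mathfrak d(\ell):=\min\{d+\ell,\ \ell_*-\ell\}.
\end{equation}

\begin{lemma}\label{conv}
Let $\cG(t)$ be a holomorphic family of operators on $|\arg t|<\arctan4$, of norm $O(|t|^{-\alpha})$ for each $\|\cdot\|_\rho$, where $\alpha\in\{0,\frac12\}$. Let $\cG*f(t)=\int_{t_0}^t\cG(t-s)f(s)\,ds$. For $\beta\in\{\frac14,\frac34\}$,
\[
[\cG*f]_{(\alpha+\beta-1)_+}+[(T\pt_t,\np,Z)\,\cG*f]_{\alpha+\beta}\lesssim T^{1-\alpha}[f]_\beta .
\]
\end{lemma}

\begin{proof}
Let $[f]_\beta=1$ and integrate along the path above. The first term is controlled by $T^{1-\alpha}\int\ell^{-\alpha}\mathfrak d^{-\beta}d\ell$. At the point $s$ we can increase $\rho$ by $\rho_0(d+\ell)/2$ while losing at most a factor $2$ in $d_a$. By \eqref{basic}, the operators $\np$ and $Z$ therefore cost a factor $(d+\ell)^{-1}$. In both cases we conclude by Lemma \ref{integral}.

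For $\pt_t$, let $\lambda$ be the first piece of the path, with $\re\lambda=cTd$. Keeping $\lambda$ fixed, we obtain
\[
\pt_t(\cG*f)=\int_0^\lambda\cG(s)\pt_tf(t-s)\,ds+\cG(\lambda)f(t-\lambda)+\int_{t_0}^{t-\lambda}\cG'(t-s)f(s)\,ds.
\]
The first two terms are $O(T^{-\alpha}d^{-\alpha-\beta})$ by \eqref{cauchy}. So is the third, by Lemma \ref{integral}, since $\ell\approx d+\ell$ on its range.
\end{proof}

We write $If=\int_{t_0}^tf\,ds$, which is the case where $\cG$ is the identity.

\begin{lemma}\label{heat}
Fix $\eta>0$ and suppose that $[H]_{3/4}+[J]_{1/4}\le1$. There are $W$ and $\mathsf c=J-DW$ with $W|_{x_3=0}=0$ and $W=IH-\eta DI\mathsf c$, such that
\[
[W]_0+[(\np,Z)W]_{3/4}\lesssim T^{1/2},\qquad[\mathsf c]_{1/4}+[(\pt_tW,D\mathsf c)]_{3/4}\le C_T .
\]
\end{lemma}

\begin{proof}
Let $\cG_{\rm Dir}$ and $\cG_{\rm Neu}$ be the Dirichlet and Neumann semigroups of $\eta D^2$. We have $X_w(x)\mp X_w(x')=(x\mp x')(1+O(\rho_0))$. By \eqref{kernel} and \eqref{A1}, both semigroups satisfy the hypothesis of Lemma \ref{conv} with $\alpha=0$, and $D\cG_{\rm Dir}$, $D\cG_{\rm Neu}$ satisfy it with $\alpha=\frac12$. Set
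\[
W=\cG_{\rm Dir}*H-\eta\,(D\cG_{\rm Neu})*J.
\]
Then $\mathsf c=\pt_t(\cG_{\rm Neu}*J)-(D\cG_{\rm Dir})*H$ and $\pt_tW+\eta D\mathsf c=H$. All the bounds follow from Lemma \ref{conv}.
\end{proof}

\subsection{The acoustic system}
\begin{lemma}\label{acoustic}
Let $\eps\le cT$ with $c$ small. Let $f$ be a scalar and $G=G^g$ a gradient field, with $[(f,G)]_{3/4}\le1$. There are $p,u$ with $u_3|_{x_3=0}=0$ such that
\begin{gather*}
[(p,u)]_0+\big[\pt_tp+\tfrac5{3\eps}\dv u-f\big]_0+\big[\pt_tu+\tfrac1\eps\nabla p-G\big]_0\lesssim T^{1/2},\\
[(\pt_t,\eps^{-1}\nabla)(p,u)]_{3/4}\lesssim1 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\eps'=\eps\sqrt{3/5}$. For each $k$, let $m=(|k|^2+\eps'^2)^{1/2}$. The fundamental solution of $m^2-\pt_\lambda^2-\pt_x^2$ is
\[
\cG(\lambda,x)=\frac1{4\pi}\int_0^\infty\exp\Big(-m^2y-\frac{\lambda^2+x^2}{4y}\Big)\frac{dy}y .
\]
It is even in $\lambda$. For $|\arg\lambda|<\pi/4$, its Fourier transform in $x$ is $e^{-\varpi\lambda}/2\varpi$, where $\varpi=(m^2+\zeta^2)^{1/2}$ and $\zeta$ is dual to $x$. Using the even and odd extensions, define
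\[
(\Phi f)_k(t)=\int\cG(\lambda,\cdot)*f_k(t+i\eps'\lambda)\,d\lambda,
\]
where $s=t+i\eps'\lambda$ runs from $t_-$ through $t$ to $t_+$. The endpoints are fixed in the variable $s$. So $\Phi f$ is holomorphic in $t$, and $(\eps'^2\pt_t^2-\Delta+\eps'^2)\Phi f=f$. Set
\[
p=\eps'^2\pt_t\Phi f-\eps\dv\Phi G,\qquad u=\eps'^2\pt_t\Phi G-\eps^{-1}\eps'^2\nabla\Phi f .
\]
Since $\Phi G$ is a gradient, the errors in the two equations are $-\eps'^2\Phi f$ and $-\eps'^2\Phi G$. Also, $u_3$ is odd. Let $\mathsf D$ denote any of $\eps'\pt_t$, $\pt_3$ and multiplication by $m$. It suffices to prove, for either parity and $[f]_{3/4}\le1$, that
\begin{equation}\label{Phi}
\eps^2[\Phi f]_0\lesssim T,\qquad\eps[\mathsf D\Phi f]_0\lesssim T\log(2/T),\qquad[\mathsf D^2\Phi f]_{3/4}\lesssim1 .
\end{equation}

\emph{The path.} By symmetry we describe only the path to $t_+$. Let $\ell=\im(s-t)/T\in[0,\ell_*]$. We first move vertically up to $\ell=cd$, and there we use the radius $\rho'=\rho$. We then move in the direction $\pm2+3i$ to the line $\re s=T$, and finally vertically to $t_+$. On these two parts we use $\rho'=(\rho-\rho_0\ell)_+$. On the oblique segment, the first entry of $d_a$ grows at a rate at least $1/6$. The second entry, evaluated at $\rho'$, is at least $\min\{d+\ell/3,3\}$ on both parts. Thus $d_a(s,\rho')\gtrsim\mathfrak d(\ell)$, as in \eqref{path}. Moreover $|\arg\lambda|\le\arctan\frac23$ and $|\lambda|\approx T\ell/\eps$.

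\emph{The kernel.} Take $w'=w\rho'/\rho$ in \eqref{kernel}. Then $|w-w'|\le\rho-\rho'\lesssim(\eps/T)|\lambda|$. Hence $X=X_w(x)\mp X_{w'}(x')$ satisfies
\[
\re(\lambda^2+X^2)\gtrsim|\lambda|^2+|x-x'|^2 .
\]
By \eqref{A1}, the kernel of $\mathsf D^n\Phi$ at a fixed $\lambda\neq0$ acts on the $k$-th mode with norm
\begin{equation}\label{kb}
\lesssim\int_0^\infty y^{-(n+1)/2}e^{-m^2y/2-c|\lambda|^2/y}dy\lesssim e^{-c'm|\lambda|}\times
\begin{cases}m^{-1},&n=0,\\ \log\big(2+\frac1{m|\lambda|}\big),&n=1,\\ |\lambda|^{-1},&n=2.\end{cases}
\end{equation}
Half of the exponential absorbs the factor $e^{(\rho-\rho')|k|}$, because $\eps/T$ is small. As $m\ge\eps'$, integration in $\lambda$ and Lemma \ref{integral} give the first two bounds in \eqref{Phi}. They also bound the contribution of $\ell\ge cd$ to $\mathsf D^2\Phi f$ by $\int_{cd}^{\ell_*}\ell^{-1}\mathfrak d^{-3/4}d\ell\lesssim d^{-3/4}$.

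\emph{The singular part.} The remaining contribution comes from the real interval $|\lambda|\le\lambda_1=cTd/\eps'$. We freeze its endpoints in the variable $s$, and split $f(s)=f(t)+(f(s)-f(t))$ before differentiating. By \eqref{cauchy}, the difference is $O(d^{-3/4}|\lambda|/\lambda_1)$. By \eqref{kb} it contributes $O(d^{-3/4})$.

For the constant $f(t)$, the derivatives $m^2$ and $m\pt_3$ have kernels which are integrable in $\lambda$, uniformly in $k$. The derivatives $\eps'\pt_t\pt_3$ and $\eps'\pt_t\,m$ give zero, since $\cG$ is even in $\lambda$. The derivative $\eps'^2\pt_t^2$ gives the operator with symbol $e^{-\varpi\lambda_1}$. Its kernel is $-2\pt_\lambda\cG(\lambda_1,\cdot)$, and its norm is
\[
\lesssim\int_0^\infty\lambda_1y^{-3/2}e^{-c\lambda_1^2/y}dy\lesssim1.
\]
Finally, $\pt_3^2\Phi f=(\eps'^2\pt_t^2+m^2)\Phi f-f$. This proves \eqref{Phi}.
\end{proof}

\section{Analysis of the Boltzmann equation}
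\subsection{Preliminaries}
Let $\Gamma_{(\pm)}(f,g)=\mu_0^{-1/2}Q_{(\pm)}(\sm f,\sm g)$ and $L=-2\Gamma(\sm,\cdot)=\nu-K$. The brackets $\la\cdot,\cdot\ra$ and the norm $\|\cdot\|$ refer to $L^2_\xi$. We write
\[
\|f\|_\nu=\|\nu^{1/2}f\|,\qquad|f|_*=\operatorname*{ess\,sup}_\xi e^{|\xi|^2/8}|f|.
\]
For functions of $\xi$, the norms $\|\cdot\|_\rho$ and $[\cdot]_\beta$ are formed with $|\cdot|_*$ in place of the absolute value. The null space $\cN$ of $L$ is spanned by
\[
\psi_0=\sm,\qquad\psi_i=\xi_i\sm\quad(1\le i\le3),\qquad\psi_4=\tfrac12(|\xi|^2-5)\sm.
\]
Let $\Psi(V)=\sum V_i\psi_i$. Let $\PP$ be the orthogonal projection onto $\cN$, and $f^\perp=\IP f$.

We use the following standard facts; see \cite[Chapter 3]{Gla} and \cite{Guo}. The operator $L$ is symmetric, $\nu\approx\la\xi\ra$, and $\la Lf,f\ra\gtrsim\|f^\perp\|_\nu^2$. The kernels $\mathbf k$ of $K$ and of $\Gamma_+(\sm,\cdot)$ satisfy
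\begin{equation}\label{grad}
|\mathbf k(\xi,\xi')|\lesssim\frac{e^{-c|\xi-\xi'|^2}}{|\xi-\xi'|},\qquad\int|\mathbf k(\xi,\xi')|e^{b(|\xi|^2-|\xi'|^2)}d\xi'\le\frac{C_b}{\la\xi\ra}\quad(0\le b<\tfrac14).
\end{equation}
Moreover $\PP\Gamma=0$, and
\begin{equation}\label{gamma}
|\nu^{-1}\Gamma_\pm(f,g)|_*\lesssim|f|_*|g|_*,\qquad\|\nu^{-1/2}\Gamma(f,g)\|\lesssim\|f\|_\nu\|g\|_\nu .
\end{equation}
Differentiating $Q(M,M)=0$ twice along Maxwellians $M$ gives
\begin{equation}\label{LG}
2\Gamma(f,g)=L(fg/\sm)\qquad(f,g\in\cN).
\end{equation}

In this section and the next, the index $j$ in $\psi_j$, $\chi_j$ and the associated quantities ranges over $\{1,2,4\}$. Then $\xi_3\psi_j\perp\cN$, and we define
\begin{equation}\label{eta}
\chi_j=L^{-1}(\xi_3\psi_j)\in\cN^\perp,\qquad\eta_j=\frac{\la\xi_3\psi_j,\chi_j\ra}{\|\psi_j\|^2}>0,\qquad\eta_0:=\eta_1=\eta_2 .
\end{equation}
The equation $\nu\chi_j=K\chi_j+\xi_3\psi_j$ and \eqref{grad} give $|\chi_j|\lesssim e^{-|\xi|^2/5}$. We also set $\chi_0=\psi_0$, $\chi_3=\psi_3$, and $\mathbf m(f)=(\la\xi_3\chi_i,f\ra)_{0\le i\le4}$. Parity and Gaussian moments give
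\begin{equation}\label{moments}
\begin{gathered}
\la\xi_3\chi_0,\Psi(V)\ra=V_3,\qquad\la\xi_3\chi_3,\Psi(V)\ra=V_0,\qquad\la\xi_3\chi_j,\Psi(V)\ra=\eta_j\|\psi_j\|^2V_j,\\
\PP(\xi_3\chi_j)=\eta_0\psi_j\quad(j=1,2),\qquad\PP(\xi_3\chi_4)=\tfrac53\eta_4(\psi_0+\psi_4).
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{mP}
\|\PP f\|\lesssim|\mathbf m(f)|+\|f^\perp\|.
\end{equation}

Define the boundary operator
\[
\cB f=\Big(f-\sqrt{2\pi\mu_0}\int_{\tilde\xi_3<0}f\sm\,|\tilde\xi_3|\,d\tilde\xi\Big)\Big|_{x_3=0,\ \xi_3>0}.
\]
Condition \eqref{BC} reads $\cB(F/\sm)=0$. The \emph{flux} of a boundary datum $r$ is $\int_{\xi_3>0}r\sm\,\xi_3\,d\xi$. The flux of $\cB f$ equals $\la\xi_3\psi_0,f\ra|_{x_3=0}$. If $\cB f=r$ has zero flux, then $r$ is orthogonal to the reflected part of $f$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{DG}
\int\xi_3|f|^2d\xi\,\Big|_{x_3=0}\le\int_{\xi_3>0}\xi_3|r|^2d\xi .
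\end{equation}

\subsection{The Knudsen layer}
Let $\cX=\cN\oplus\operatorname{span}\{\chi_j\}$. A \emph{slip vector} is a vector $\sigma=(0,\sigma_1,\sigma_2,0,\sigma_4)$. The next lemma is a variant of the half-space theory of \cite{BCN}, for sources which need not decay on the scale $h$. The artificial damping in its proof follows \cite{UYY,Gol}.

\begin{lemma}\label{knudsen}
Let $h$ be small. Suppose that $S\perp\cX$ at each point, and that $r$ has zero flux. There are $g$ and a slip vector $\sigma(x_\parallel)$, depending linearly on $(S,r)$, such that
\begin{equation}\label{KL}
h\xi_3\pt_3g+Lg=S,\qquad\PP(\xi_3g)=0,\qquad\cB(g+\Psi(\sigma))=r,
\end{equation}
and $\|g\|_\rho+\|\sigma\|_\rho\lesssim\|S/\nu\|_\rho+\|r\|_\rho$.
\end{lemma}

\begin{proof}
We work with one Fourier mode and the variable $y=x_3/h$. We first take $w=0$, and we may assume that the data are real.

\emph{Uniqueness.} Let $g\in L^2$ solve \eqref{KL} with $S=0$ and $r=0$. We have $\PP(\xi_3g)=0$ and $\la\xi_3\Psi(\sigma),\Psi(\sigma)\ra=0$. So \eqref{DG}, applied to $g+\Psi(\sigma)$, gives $\la\xi_3g,g\ra(0)\le0$. The energy identity forces $Lg=0$, and then $\pt_yg=0$ and $g=0$. Hence $\cB\Psi(\sigma)=0$, which implies $\sigma=0$.

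\emph{A damped problem.} Let $\Pi g=\sum_{i=0}^4\la\xi_3\chi_i,g\ra\xi_3\chi_i$. By \eqref{mP}, $\la(L+\Pi)g,g\ra\gtrsim\|g\|_\nu^2$. For each $\sigma$, Lemma \ref{slab}(a) solves
\[
\xi_3\pt_yg+(L+\Pi)g=S,\qquad\cB g=r-\cB\Psi(\sigma).
\]
The energy estimate persists with the weight $e^{-c|y-y_0|}$, for small $c$ and any $y_0\geq0$. This bounds the local $L^2$ norms in Lemma \ref{slab}(b), and we obtain
\begin{equation}\label{damp}
\sup_y\la hy\ra^{3/4}|g|_*\lesssim\sup_y\la hy\ra^{3/4}|S/\nu|_*+|r|_*+|\sigma| .
\end{equation}

\emph{Removal of the damping.} By \eqref{moments}, the form $\la\xi_3\,\cdot,\cdot\ra$ is nondegenerate on the eight-dimensional space $\cX$. It vanishes on $\cX_0=\operatorname{span}\{\psi_0,\psi_1,\psi_2,\psi_4\}$, so $\cX_0$ is its own orthogonal complement in $\cX$. Let $g_c\in\cX$ be the projection of $g$ for this form. Since $L\cX\subset\xi_3\cX$ and $S\perp\cX$, testing the equation with $g_c$ gives
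\[
\tfrac12\la\xi_3g_c,g_c\ra(0)=\int_0^\infty\la(L+\Pi)g_c,g_c\ra\,dy .
\]
We have $\la\xi_3\psi_0,g(0)\ra=0$, because the boundary datum has zero flux. Suppose that the three numbers $\la\xi_3\psi_j,g(0)\ra$ also vanish. Then $g_c(0)\in\cX_0$, so $g_c\equiv0$. It follows that $\Pi g=0$ and $\PP(\xi_3g)=0$, and $g$ solves \eqref{KL}.

The three numbers are affine functions of $\sigma$. Their linear part does not depend on $h$, and it is injective by the uniqueness just proved. So exactly one $\sigma$ makes them vanish. By \eqref{damp} this $\sigma$ is bounded by the data, and hence so is $g$.

\emph{Analyticity.} For real $w$, the function $g_w=g\circ X_w$ solves \eqref{KL} with the source
\[
X_w'\,S\circ X_w-w\varphi'Lg_w.
\]
The last term is orthogonal to $\cX$, since $\la Lg_w,\chi_j\ra=\la\xi_3g_w,\psi_j\ra=0$. Also $|Lg_w/\nu|_*\lesssim|g_w|_*$. For $|w|\le5\rho_0$, with $\rho_0$ small, a Neumann series solves this problem holomorphically in $w$. By uniqueness its sum is the required extension of $g\circ X_w$.
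\end{proof}

\subsection{Equations for the residual}
Let $M_V$ be the Maxwellian with pressure $1+\eps p$, velocity $\eps u$ and temperature $1+\eps\theta$. Put
\[
f_V=\frac{M_V-\mu_0}{\eps\sm}=\Psi(V)+O(\eps|V|^2).
\]
A \emph{state} is a triple $X=(V,g,\sigma)$, where $\sigma$ is a slip vector, such that
\begin{equation}\label{state}
V|_{x_3=0}=(p|_{x_3=0},0,0,0,0)+\eps\delta\sigma,\qquad\la\xi_3\psi_0,g\ra=0 .
\end{equation}
States form a vector space. To a state we associate the density
\[
F_X=M_V+\eps^2\delta\sm\,g
\]
and three lists of quantities,
\[
\bT(X)=(V,\np V,ZV,\pt_3u_3),\quad\bA(X)=(\pt_tV,\eps^{-1}\nabla p,\eps^{-1}\dv u),\quad\bK(X)=(V,DV,g,\sigma).
\]
Let $\mathcal R(F)=\eps\pt_tF+\xi\cdot\nabla F-h^{-1}Q(F,F)$. We define $\Res(X)=(E,S,r)$ by
\begin{equation}\label{resdef}
\frac{\mathcal R(F_X)}{\sm}=\eps^2\Psi(E)+\frac\eps\delta S,\qquad\PP S=0,\qquad\cB\Big(\frac{F_X}{\sm}\Big)=\eps^2\delta r .
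\end{equation}
By \eqref{state}, $r$ has zero flux. We measure such triples by
\[
\tn(E,S,r)\tn_a=[E]_{3/4,a}+[S/\nu]_{1/4,a}+[r]_{1/4,a}.
\]

The part of the residual which we shall invert is $\Res^0(X)=(E^0,S^0,r^0)$, where
\begin{equation}\label{lin}
\begin{aligned}
E^0&=\mathcal E^0V+D\Psi^{-1}\PP(\xi_3g),\\
S^0&=\IP\,\xi_3\big(D\Psi(V)+h\pt_3g\big)+Lg,\\
r^0&=\cB(g+\Psi(\sigma)),
\end{aligned}
\end{equation}
and
\[
\mathcal E^0V=\big(\pt_tp+\tfrac5{3\eps}\dv u,\ \ \pt_tu+\tfrac1\eps\nabla p,\ \ \pt_t\theta+\tfrac2{3\eps}\dv u\big).
\]

To compute the rest, recall that the conservative Euler operator equals the primitive one multiplied by the Jacobian of the conserved variables. That is, $\PP(\pt_t+\eps^{-1}\xi\cdot\nabla)f_V=\PP(\pt_Vf_V\cdot\mathcal E(V))$, where
\[
\mathcal E(V)=\pt_tV+u\cdot\nabla V+\frac1\eps\Big(\tfrac53(1+\eps p)\dv u,\ \frac{1+\eps\theta}{1+\eps p}\nabla p,\ \tfrac23(1+\eps\theta)\dv u\Big).
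\]
Since $Q(M_V,M_V)=0$ and $\cB(M_{(p,0,0)}/\sm)=0$, we find, with $\pt'=\eps\pt_t+\xi_\parallel\cdot\np$,
\begin{equation}\label{full}
\begin{aligned}
E&=E^0+u\cdot\nabla V+\eps N_1+\delta\Psi^{-1}\PP\pt'g,\\
S&=S^0+\IP\big(\delta\pt'f_V+h\pt'g+\eps\xi_3DN_2\big)-2\eps\Gamma(f_V,g)-\eps^2\delta\Gamma(g,g),\\
r&=r^0+\eps N_3 .
\end{aligned}
\end{equation}
Here $N_1$ is analytic in $V$ and linear in $(\bA(X),u\cdot\nabla V)$. The function $N_2=(f_V-\Psi(V))/\eps$ is analytic in $V$, and $N_3$ is analytic in $(p|_{x_3=0},\sigma)$. They are power series without constant term. For small $\eps$ these series converge uniformly on bounded sets, in $|\cdot|_*$ with any additional polynomial weight.

\subsection{The linear correction}
\begin{proposition}\label{solver}
Let $\eps\le cT$, $\kappa\Lambda\le1$ and $a-1/\Lambda\ge\frac12$, with $h$ small, and put $\mathfrak o=\eps+(\kappa\Lambda)^{1/2}$. Suppose that $\tn(E,S,r)\tn_a\le1$, that $\PP S=0$, and that $r$ has zero flux. There is a state $X$, depending linearly on $(E,S,r)$, such that on $\cD_{a-1/\Lambda}$
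\begin{gather}
[\bT(X)]_{3/4}+\tn\Res^0(X)-(E,S,r)\tn\le CT^{1/2}+C_T\mathfrak o,\label{sol1}\\
[\bA(X)]_{3/4}+[\bK(X)]_{1/4}\le C_T.\label{sol2}
\end{gather}
\end{proposition}

\begin{proof}
In Steps 1--3 all norms are taken on $\cD_a$. Write $E=(E_0,E_u,E_4)$.

\emph{Step 1: the acoustic part.} Let $(p,u^a)$ be given by Lemma \ref{acoustic}, with $f=E_0$ and $G=E_u^g$. Put
\[
b=(u^a_\parallel,0,\tfrac25p)|_{x_3=0},\qquad V^1=(p,u^a,\tfrac25p)-\cL b .
\]
The last four components of $V^1$ vanish on the wall, and $\dv u^1=\dv u^a$. By \eqref{lift},
\begin{equation}\label{V1}
[V^1]_0+[\nabla V^1]_{3/4}\lesssim T^{1/2}+\eps,\qquad[(\pt_tV^1,\eps^{-1}\nabla p,\eps^{-1}\dv u^1)]_{3/4}\lesssim1.
\end{equation}
Define
\[
H=(0,E^s_u,E_4-\tfrac25E_0)+\pt_t\cL b .
\]
Then $[H]_{3/4}\lesssim1$. The field $(H_1,H_2,H_3)$ is divergence free, and $H_3|_{x_3=0}=0$.

\emph{Step 2: the viscous part.} Let $J_j=\la S,\chi_j\ra/\la\xi_3\psi_j,\chi_j\ra$. Lemma \ref{heat}, with data $(\eta_j,H_j,J_j)$, gives $W_j$ and $\mathsf c_j=J_j-DW_j$. Put
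\[
\Theta=\delta\eta_0\np\cdot I(\mathsf c_1,\mathsf c_2)-\eps\delta\eta_4\mathsf c_4,\qquad V^2=(0,\,W_1,\,W_2,\,IH_3+\Theta,\,W_4).
\]
From $W_j=IH_j-\eta_jDI\mathsf c_j$ we obtain the exact identity
\begin{equation}\label{div2}
\dv u^2=-\eps\eta_4D\mathsf c_4 .
\end{equation}
Lemma \ref{conv} gives
\begin{equation}\label{Theta}
[IH_3]_0+[\np IH_3]_{3/4}\lesssim T,\qquad[\Theta]_{1/4}\le C_T\delta .
\end{equation}

\emph{Step 3: the kinetic part.} The function $S-\sum_jJ_j\xi_3\psi_j$ is orthogonal to $\cX$, and $r-\cB\sum_j\mathsf c_j\chi_j$ has zero flux. Let $(g^\flat,\sigma)$ be given by Lemma \ref{knudsen} for these data. Set
\[
g=g^\flat+\sum_j\mathsf c_j\chi_j,\qquad V^3=\cL(\eps\delta\sigma_1,\eps\delta\sigma_2,-\Theta|_{x_3=0},\eps\delta\sigma_4),\qquad V=V^1+V^2+V^3 .
\]
Then $X=(V,g,\sigma)$ satisfies \eqref{state}, and $[(g,\sigma)]_{1/4}\le C_T$. The tangential mean of $\Theta$ carries a factor $\eps$. So \eqref{lift}, \eqref{cauchy} and \eqref{Theta} give
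\begin{equation}\label{V3}
[(V^3,\eps^{-1}\dv u^3)]_{1/4}+[(\pt_t,\nabla)V^3]_{5/4}+[(\pt_t,\np)\Theta]_{5/4}\le C_T\delta .
\end{equation}

\emph{Step 4: the errors.} Clearly $r^0=r$. By \eqref{moments},
\[
D\Psi^{-1}\PP(\xi_3g)=\big(\tfrac53\eta_4D\mathsf c_4,\ \eta_0D\mathsf c_1,\ \eta_0D\mathsf c_2,\ 0,\ \tfrac53\eta_4D\mathsf c_4\big).
\]
In the pressure equation this term is cancelled by \eqref{div2}. For $u_1$, $u_2$ and $\theta-\frac25p$ we use $\pt_tW_j+\eta_jD\mathsf c_j=H_j$. We obtain
\[
E^0-E=(0,0,0,\pt_t\Theta,0)+\mathcal E^0V^3+E^a,
\]
where $E^a$ consists of the errors in Lemma \ref{acoustic}, so that $[E^a]_0\lesssim T^{1/2}$. From $\mathsf c_j+DW_j=J_j$ we obtain
\[
S^0-S=\sum_j\xi_3\psi_j\,\delta\pt_3(V^1_j+V^3_j)+\IP\,\xi_3\Big(\psi_3\,\delta\pt_3u_3+\eps\delta\sum_j\chi_jD\mathsf c_j\Big).
\]

We now pass to $\cD_{a-1/\Lambda}$. By \eqref{cauchy}, lowering the index of a norm by $\frac12$ costs a factor $\Lambda^{1/2}$. Hence the derivatives in \eqref{V3} have $[\cdot]_{3/4}\le C_T\delta\Lambda^{1/2}$. After multiplication by $\delta$ they have $[\cdot]_{1/4}\le C_T\kappa\Lambda$. In the same way, $\delta\nabla V^1$, $\delta\np W_j$ and $\delta D\mathsf c_j$ have $[\cdot]_{1/4}\le C_T\delta\Lambda^{1/2}$.

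For $\pt_3u_3$ and $Zu_3$ we use $\pt_3u_3=\dv u-\np\cdot u_\parallel$, where $[\dv u]_{3/4}\le C_T\eps$ by \eqref{V1}, \eqref{div2} and \eqref{V3}. This proves the bound on the residual in \eqref{sol1}. Together with \eqref{V1}, \eqref{Theta} and Lemma \ref{heat}, the same estimates give the bounds on $\bT$, $\bA$ and $\bK$.
\end{proof}

\subsection{An exponentially accurate solution}\label{s:iter}
\begin{proposition}\label{approx}
There is $T>0$, depending only on the data, with the following property. Let $0<\tau\le T/2$ and $\vartheta=\tau/8T$. There are $c_0,C_\tau>0$ such that, for all sufficiently small $\eps$ and $\kappa$, there is a state $X$ on $\cD_{1-3\vartheta}$, real for real $t$, with
\[
\tn\Res(X)\tn\le e^{-c_0/\kappa},\qquad[V-(0,U,0)]_0\le C_\tau(\eps+\delta),\qquad[g]_0\le C_\tau .
\]
\end{proposition}

\begin{proof}
In this proof $C_\tau$ may depend on both $T$ and $\tau$.

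\emph{The first state.} Apply Lemma \ref{knudsen} with $S=0$ and $r=\cB(DU_1\chi_1+DU_2\chi_2)$ to obtain $(g^\flat,\sigma)$. Let $X_0$ consist of this $\sigma$ and
\[
V=(\eps P,U,0)+\eps\delta\cL(\sigma_1,\sigma_2,0,\sigma_4),\qquad g=g^\flat-DU_1\chi_1-DU_2\chi_2 .
\]
We use \eqref{U2} on $\cD_{1-\vartheta}$, and \eqref{cauchy} to bound derivatives in $(t,x_\parallel)$ on $\cD_{1-2\vartheta}$. We have $r^0=0$ and $S^0=O(\delta)$. Up to $O(\eps)$, the vector $E^0+u\cdot\nabla V$ reduces to the momentum residual in \eqref{U2}. The other terms in \eqref{full} are $O(\eps+\delta)$. Thus, on $\cD_{1-2\vartheta}$ and for small $\eps$,
\[
\tn\Res(X_0)\tn\le C_\tau(\eps+\delta),\qquad[\bT(X_0)]_0\le K_0,\qquad[(\bA,\bK)(X_0)]_0\le K_1.
\]
By \eqref{U1}, $K_0$ is independent of $T$ and $\tau$. The constant $K_1$ may depend on them.

\emph{One step.} Let $X$ and $X+\dot X$ be states which satisfy the last two bounds on $\cD_{a-1/\Lambda}$, with constants $K_0+1$ and $K_1+1$. Suppose that $\kappa\Lambda\le1$. We claim that
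\begin{equation}\label{lip}
\begin{aligned}
&\tn\Res(X+\dot X)-\Res(X)-\Res^0(\dot X)\tn_{a-1/\Lambda}\\
&\qquad\le C(K_0+1)[\bT(\dot X)]_{3/4,a}+C_\tau\mathfrak o\big([(\bT,\bA)(\dot X)]_{3/4,a}+[\bK(\dot X)]_{1/4,a}\big).
\end{aligned}
\end{equation}
We go through the terms of \eqref{full}.
\begin{itemize}
\item Since $u_3|_{x_3=0}=0$, the convection term $u\cdot\nabla V=u_\parallel\cdot\np V+(u_3/\varphi)ZV$ is a bounded bilinear function of $\bT(X)$, by \eqref{basic}. It gives the first term on the right.
\item The terms containing $N_1$, $DN_2$, $N_3$ and $\Gamma$ have a factor $\eps$. Those in $S$ and $r$ involve only $\bK(X)$. By \eqref{gamma} and the algebra property, they are Lipschitz with constant $C_\tau\eps$.
\item The term $\delta\pt'f_V$ requires passing from $[(\pt_t,\np)\dot V]_{3/4}$ to the index $\frac14$. It therefore costs $\delta\Lambda^{1/2}$.
\item We have $[(\pt_t,\np)\dot g]_{5/4}\le C_T[\dot g]_{1/4}$. So $\delta\pt'\dot g$ costs $\delta\Lambda^{1/2}$ in $E$, and $h\pt'\dot g$ costs $\eps\kappa\Lambda$ in $S$.
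\end{itemize}
This proves \eqref{lip}.

\emph{The iteration.} Let $N=\lfloor c_*/\kappa\rfloor$, with $c_*$ to be chosen. For $1\le n\le N$ put
\[
\Lambda_n^{-1}=\frac\vartheta8\Big(\frac1{n^2}+\frac1N\Big),\qquad a_0=1-2\vartheta,\qquad a_n=a_{n-1}-\frac2{\Lambda_n}.
\]
Then $a_N\ge1-3\vartheta$ and $\kappa\Lambda_n\le8c_*/\vartheta$. Let $X_n=X_{n-1}+\dot X_n$, where $\dot X_n$ is given by Proposition \ref{solver} on $\cD_{a_{n-1}}$, with data $-\Res(X_{n-1})$ and $\Lambda=\Lambda_n$. Let $\varrho_n=\tn\Res(X_n)\tn_{a_n}$.

By \eqref{sol1}, \eqref{sol2} and \eqref{cauchy},
\begin{equation}\label{incr}
[(\bT,\bA,\bK)(\dot X_n)]_{0,a_n}\le C_\tau n^2\varrho_{n-1}.
\end{equation}
As long as the bounds $K_0+1$ and $K_1+1$ hold, \eqref{sol1}, \eqref{sol2} and \eqref{lip} give
\[
\varrho_n\le\Big(C(K_0+1)T^{1/2}+C_\tau\big(\eps+(8c_*/\vartheta)^{1/2}\big)\Big)\varrho_{n-1}.
\]
Choose $T$ so that the first term in the bracket is at most $\frac14$. This choice does not involve $\tau$. Then choose $c_*$ and $\eps$ so small that the second term is at most $\frac14$.

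By induction $\varrho_n\le2^{-n}\varrho_0$. Indeed, the sum of the increments \eqref{incr} is then at most $C_\tau(\eps+\delta)\le1$, so the bounds $K_0+1$ and $K_1+1$ persist. We take $X=X_N$. The domains are symmetric and every operation commutes with complex conjugation, so $X$ is real for real $t$.
\end{proof}

\subsection{$L^2$ estimate for the remainder}
From now on $T$ and $\tau$ are fixed, constants may depend on them, and $t$ is real. Let $X$ be the state of Proposition \ref{approx}, and write
\[
F_a=F_X=\mu_0+\eps\sm f_a,\qquad f_a=f_V+\eps\delta g.
\]
These functions are defined for $t\in(3\tau/8,\,2T-3\tau/8)$. Fix a smooth $\zeta(t)\in[0,1]$ with compact support in this interval, equal to $1$ on $[\tau/2,7T/4]$. On the support of $\zeta$, all derivatives of $f_a$ in $(t,x_\parallel)$ are bounded in $|\cdot|_*$, and
\begin{equation}\label{fa}
\la x_3\ra^{3/4}|f_a-U\cdot\xi\sm|_*\lesssim\eps+\delta,\qquad|U|+|\pt_tU|+\delta|\nabla U|\lesssim1 .
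\end{equation}

For $s\in[0,1]$ and $t\in\R$, consider the linear problem
\begin{equation}\label{rem}
\pt_tf+\frac1\eps\xi\cdot\nabla f+\frac1{\kappa\eps^2}Lf-\frac{2s}{\kappa\eps}\Gamma(\zeta f_a,f)=G+\frac S{\eps\delta},\qquad\cB f=\eps\delta r,
\end{equation}
where $\PP S=0$ and $r$ has zero flux. Fix $\gamma_0>0$ and let $\gamma=\gamma_0/\kappa$. Let $\hat f(\omega,k,x_3,\xi)$ be the Fourier transform of $e^{-\gamma t}f$ in $(t,x_\parallel)$. Define
\[
\|f\|_{\mathsf L}^2=\sum_k\int\la\omega,k\ra^6\int_0^\infty\|\hat f\|_\nu^2\,dx_3\,d\omega,\qquad\|f\|_{\mathsf B}^2=\sum_k\int\la\omega,k\ra^4\sup_{x_3}|\hat f|_*^2\,d\omega .
\]
Let $\|f\|_{\mathsf X}=\|f\|_{\mathsf L}+\|f\|_{\mathsf B}$, and measure the data by
\[
\mathsf S=\|G/\nu\|_{\mathsf X}+\|S/\nu\|_{\mathsf X}+\Big(\sum_k\int\la\omega,k\ra^6|\hat r|_*^2\,d\omega\Big)^{1/2}.
\]

\begin{lemma}\label{L2}
For every $\gamma_0>0$, if $\eps$ and $\kappa$ are small enough, each solution $f\in\mathsf X$ of \eqref{rem} satisfies
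\[
\|f\|_{\mathsf L}+\eps^{-1}\|f^\perp\|_{\mathsf L}\le\kappa^{-C}\mathsf S .
\]
\end{lemma}

\begin{proof}
Let $\tilde U=s\zeta U$ and $q=\tilde U\cdot\xi\,\mathbf 1_{|\xi|\le R}$, where $R$ is large and $\eps R$ is small. We test \eqref{rem} with $e^{-2\gamma t}(1-\eps q)f$. The identity is justified by mollifying in $(t,x_\parallel)$. Since $q=0$ on the wall, \eqref{DG} bounds the boundary term by $\eps\kappa$ times the square of the norm of $r$. The derivatives of the multiplier contribute
\[
|(\eps\pt_t+\xi\cdot\nabla)q|f^2\lesssim R^2\delta^{-1}f^2.
\]

For the collision terms, set $f_\natural=f^\perp-\eps\IP(\tilde U\cdot\xi\,\PP f)$. By \eqref{LG},
\[
Lf-2\eps s\Gamma(\zeta f_a,f)=Lf_\natural+e_1,\qquad\IP\big((1-\eps q)f\big)=f_\natural+e_2,
\]
where
\begin{align*}
e_1&=-2\eps\Gamma(s\zeta f_a,f^\perp)-2\eps\Gamma(s\zeta f_a-\tilde U\cdot\xi\sm,\PP f),\\
e_2&=\eps\IP\big((\tilde U\cdot\xi-q)\PP f-qf^\perp\big).
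\end{align*}
By \eqref{gamma} and \eqref{fa},
\[
\|\nu^{-1/2}e_1\|+\|e_2\|_\nu\lesssim\eps R\|f_\natural\|_\nu+\eps\,(\delta+\eps R+R^{-1})\|f\| .
\]
The collision terms are therefore bounded below by
\[
\frac1{\kappa\eps^2}\la Lf_\natural+e_1,f_\natural+e_2\ra\ge\frac c{\kappa\eps^2}\|f_\natural\|_\nu^2-\frac C\kappa(\delta+\eps R+R^{-1})^2\|f\|^2 .
\]
Choose first $R$, and then $\eps$ and $\kappa$, so that
\[
C(\delta+\eps R+R^{-1})^2+CR^2\delta\le\gamma_0/4.
\]
All the negative terms are then absorbed by the term $\gamma(1-\eps q)f^2$ which comes from the time weight.

Since $\PP S=0$, the sources contribute at most
\[
C\|\nu^{-1/2}G\|\big(\|f_\natural\|_\nu+\|f\|\big)+C\|\nu^{-1/2}S\|\Big(\frac{\|f_\natural\|_\nu}{\eps\delta}+\frac{\|f\|}\delta\Big).
\]
Young's inequality bounds $f$ and $\eps^{-1}f_\natural$ in the weighted $L^2$ norm, with a loss of a power of $\kappa$ only. Since $\|f^\perp\|_\nu\lesssim\|f_\natural\|_\nu+\eps\|f\|$, this is the claim without derivatives.

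Now differentiate \eqref{rem} in $(t,x_\parallel)$. The commutators are sources of type $S$. They are sums of terms $\delta^{-1}\Gamma(\pt^\alpha(\zeta f_a),\pt^{\alpha'}f)$, with fewer derivatives on $f$. Induction on the order, up to three, completes the proof.
\end{proof}

\subsection{$L^\infty$ estimate for the remainder}
\begin{proposition}\label{stab}
Under the same smallness conditions, let the data of \eqref{rem} be supported in $t\ge\tau/2$, with $\mathsf S<\infty$. There is a unique solution $f\in\mathsf X$. It is supported in $t\ge\tau/2$, and $\|f\|_{\mathsf X}\le\kappa^{-C}\mathsf S$.
\end{proposition}

\begin{proof}
We first prove the estimate. Let $\mathsf Q=2s\Gamma(\zeta f_a,f)$. For each $(\omega,k)$,
\begin{equation}\label{1D}
\big(h\xi_3\pt_3+L+z\big)\hat f=\eps\hat{\mathsf Q}+\kappa\eps^2\hat G+\eps\delta\hat S,\qquad z=\kappa\eps^2(\gamma+i\omega)+ih\,\xi_\parallel\cdot k .
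\end{equation}
Apply Lemma \ref{slab}(b) in the variable $y=x_3/h$, with $b=0$. By \eqref{mP},
\begin{equation}\label{Linf}
\sup_{x_3}|\hat f|_*\lesssim\sup_{x_3}|\mathbf m(\hat f)|+h^{-1/2}\|\hat f^\perp\|_{L^2_{x_3,\xi}}+\eps\sup_{x_3}\big|\nu^{-1}(\hat{\mathsf Q},\hat G,\hat S)\big|_*+|\hat r|_* .
\end{equation}
Testing \eqref{1D} with the functions $\chi_i$ expresses $\pt_3\mathbf m(\hat f)$ through the other terms. By the Sobolev inequality on $\R_+$,
\[
\sup_{x_3}|\mathbf m(\hat f)|\le\kappa^{-C}\Big(\la\omega,k\ra\|\hat f\|_{L^2}+\eps^{-1}\|\hat f^\perp\|_{L^2}+\big\|\nu^{-1/2}(\hat{\mathsf Q},\hat G,\hat S)\big\|_{L^2}\Big).
\]
Multiply \eqref{Linf} by $\la\omega,k\ra^2$ and take the $L^2$ norm in $(\omega,k)$. By \eqref{gamma} and Young's inequality,
\[
\|\mathsf Q/\nu\|_{\mathsf L}\lesssim\|f\|_{\mathsf L},\qquad\|\mathsf Q/\nu\|_{\mathsf B}\lesssim\|f\|_{\mathsf B}.
\]
Since $h^{-1/2}\le\kappa^{-1/2}\eps^{-1}$, Lemma \ref{L2} gives $\|f\|_{\mathsf B}\le\kappa^{-C}\mathsf S+C\eps\|f\|_{\mathsf B}$. This proves the estimate, uniformly in $s$.

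For $s=0$, Lemma \ref{slab}(a) solves \eqref{1D}, because $\re z>0$. The estimates above, applied to each $(\omega,k)$, show that the solution belongs to $\mathsf X$. It depends holomorphically on $\gamma+i\omega$, and its $L^2$ bound is uniform as $\gamma$ increases. The Paley--Wiener theorem therefore gives the support property. The map $f\mapsto\nu^{-1}\Gamma(\zeta f_a,f)$ is bounded on $\mathsf X$ and preserves supports. The method of continuity now yields the solution for every $s\in[0,1]$.
\end{proof}

\section{Proof of the main theorem}
Let $\tau_i=(4+i)\tau/8$ for $0\le i\le4$, so that $\tau_0=\tau/2$ and $\tau_4=\tau$. Choose smooth functions $\zeta_1,\zeta_2$ with values in $[0,1]$ as follows. The function $\zeta_1$ is supported in $[\tau_0,7T/4]$ and equals $1$ on $[\tau_1,3T/2]$. The function $\zeta_2$ is supported in $[\tau_1,\tau_4]$ and equals $1$ on $[\tau_2,\tau_3]$. Put
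\[
\mathsf w=\la x_3\ra^{3/4}e^{|\xi|^2/8},\qquad c_1=\tfrac18\inf\nu,\qquad\iota=\exp\Big(-\frac{c_1\tau}{16\kappa\eps^2}\Big).
\]

\paragraph{Existence.}
Let $(E_a,S_a,r_a)=\Res(X)$ and $\gamma_0=c_0/8T$. We solve \eqref{rem} with $s=1$ and
\begin{equation}\label{nl}
G=-\zeta_1\Psi(E_a)+\frac{\iota\zeta_2\nu}{\kappa\eps^3\mathsf w},\qquad S=-\zeta_1S_a+\frac\zeta\delta\Gamma(f,f),\qquad r=-\zeta_1r_a .
\end{equation}
By Proposition \ref{approx} and Cauchy's estimates, the terms which do not involve $f$ have $\mathsf S\le\kappa^{-C}e^{-c_0/\kappa}$. Here we use that $\la x_3\ra^{-3/4}\in L^2$, and that $\iota/\kappa\eps^3\le e^{-c_0/\kappa}$ for small $\eps$ and $\kappa$.

Since $\la\omega,k\ra^{-2}\in L^2(\R\times\mathbb Z^2)$, the norm $\|f\|_{\mathsf B}$ controls $\sum_k\int\sup_{x_3}|\hat f|_*\,d\omega$. By \eqref{gamma} and Young's inequality,
\[
\|\zeta\nu^{-1}\Gamma(f,f')\|_{\mathsf X}\le\kappa^{-C}e^{2\gamma T}\|f\|_{\mathsf X}\|f'\|_{\mathsf X},\qquad e^{2\gamma T}=e^{c_0/4\kappa}.
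\]
For small $\kappa$, Proposition \ref{stab} shows that \eqref{rem} and \eqref{nl} define a contraction on the ball of radius $e^{-3c_0/4\kappa}$, among functions supported in $t\ge\tau_0$. Its fixed point is real, is continuous in $t$ with values in $L^\infty$, and satisfies
\begin{equation}\label{fsmall}
\sup_{t\le2T}\Big(\sup_x|f|_*+\|f\|_{L^2_{x,\xi}}\Big)\lesssim e^{-c_0/2\kappa}.
\end{equation}

Let $F=F_a+\eps\sm f$. By \eqref{resdef}, on $[\tau_0,3T/2]$ we have
\begin{equation}\label{forced}
h\mathcal R(F)=(1-\zeta_1)h\mathcal R(F_a)+\iota\zeta_2\frac{\nu\sm}{\mathsf w},\qquad\cB\Big(\frac F{\sm}\Big)=(1-\zeta_1)\eps^2\delta r_a .
\end{equation}
In particular, $F$ solves \eqref{BE}--\eqref{BC} on $[\tau,3T/2]$.

\paragraph{Positivity.}
Let $F_\pm$ be the positive and negative parts of $F$, and let $n=F_-/\sm$. We have $|F/\sm-\sm|_*\lesssim\eps$. Given $R_1$, if $\eps$ is small, this has three consequences. First, $n=0$ for $|\xi|\le R_1$. Second, the outgoing mass flux at the wall is positive. Third, $Q_-(F,F)=\nu_FF$ with $\nu/2\le\nu_F\le2\nu$.

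For $|\xi|>R_1$, \eqref{grad} and \eqref{gamma} give
\begin{equation}\label{gain}
\frac{Q_+(F,F)}{\sm}\ge-2\Gamma_+\Big(\frac{F_+}{\sm},n\Big)\ge-C(R_1^{-2}+\eps)\,\nu e^{-|\xi|^2/8}|n|_* .
\end{equation}
We integrate \eqref{forced} along characteristics, with the damping $\nu_F/\kappa\eps^2$. Over a time $t'$ the weight $\mathsf w$ changes by a factor of at most $e^{|\xi|t'/\eps}\le e^{\nu t'/8\kappa\eps^2}$. The damping absorbs this factor, and also a factor $e^{c_1t'/\kappa\eps^2}$. For $R_1$ large and $\eps$ small, the contribution of \eqref{gain} to $\sup\mathsf wn$ is then at most half of that supremum, with or without the exponential time weight. To know that the supremum is finite before we absorb it, we first replace $\la x_3\ra$ by $\min\{\la x_3\ra,A\}$, and then let $A\to\infty$.

At time $\tau_0$ we have $F=F_a$, so $\mathsf wn\lesssim1$. On $[\tau_0,\tau_1]$ the terms containing $1-\zeta_1$ obey the same weighted bound, with the factor $\nu$ in the interior. Hence $\mathsf wn\lesssim1$ at time $\tau_1$. After $\tau_1$, the source in \eqref{forced} and the incoming boundary values are nonnegative. Therefore
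\begin{equation}\label{decay}
\|\mathsf wn(t)\|_{L^\infty}\lesssim e^{-c_1(t-t')/\kappa\eps^2}\|\mathsf wn(t')\|_{L^\infty}\qquad(\tau_1\le t'\le t\le3T/2).
\end{equation}
In particular $\mathsf wn\lesssim\iota^2$ on $[\tau_2,\tau_3]$. On this interval, by \eqref{gain}, the sum of $Q_+(F,F)$ and the source is at least $\iota\nu\sm/2\mathsf w$ for $|\xi|>R_1$.

Follow a characteristic with $|\xi|>R_1$ backward from time $\tau_3$. If it meets the wall after time $\tau_2$, then $F(\tau_3)\ge0$ at its endpoint. Otherwise Duhamel's formula gives
\[
F(\tau_3)\ge(c\iota-C\iota^2)\,\sm/\mathsf w\ge0.
\]
Thus $n(\tau_3)=0$. By \eqref{decay}, $F\ge0$ on $[\tau_3,3T/2]$, which contains $[\tau,T+\tau]$.

\paragraph{Convergence.}
We have
\[
\frac{F-\mu}{\eps\sm}=\big(f_V-f_{(0,U^0,0)}\big)+\eps\delta g+f .
\]
By Proposition \ref{approx} and \eqref{U1}, the first two terms are $O((\eps+\delta)/\mathsf w)$. Together with \eqref{fsmall}, this proves (i).

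For (ii), let $F_\tau$ be the solution given by (i). The problem is autonomous, so $F_\tau(\cdot+\tau)$ is a solution on $[0,T]$. By the continuity statement in Proposition \ref{EP},
\[
\sup_{0\le t\le T}\frac1\eps\|F_\tau(t+\tau)-\mu(t)\|_{\mathbb H}\le C_\tau(\eps+\sqrt\kappa)+o(1),
\]
where $o(1)\to0$ as $\tau\to0$, uniformly in $\eps$ and $\kappa$. Let $\tau=\tau(\eps,\kappa)$ tend to zero so slowly that $\eps,\kappa\le\eps_\tau$ and $C_\tau(\eps+\sqrt\kappa)\to0$. This completes the proof of Theorem \ref{main}.\qed

\section{Appendix}
\subsection{Elementary lemmas}
\begin{lemma}\label{integral}
Let $0<d\le\ell_*\lesssim1$ and $\mathfrak d=\min\{d+\ell,\ell_*-\ell\}$. Let $0\le\alpha<1$, $\alpha'\ge0$ and $0<\beta<1$, with $\alpha+\alpha'+\beta\ne1$. Then
\[
\int_0^{\ell_*}\ell^{-\alpha}(d+\ell)^{-\alpha'}\mathfrak d^{-\beta}\,d\ell\lesssim d^{-(\alpha+\alpha'+\beta-1)_+}.
\]
\end{lemma}

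\begin{proof}
For $\ell\le\ell_*/2$ we have $\mathfrak d\gtrsim d+\ell$, and the bound is immediate. The range $\ell\ge\ell_*/2$ contributes $O(\ell_*^{1-\alpha-\alpha'-\beta})$.
\end{proof}

The next statement is a form of the abstract Cauchy--Kovalevskaya theorem; compare \cite{Caf90,SC}.

\begin{lemma}\label{CK}
Let $|\cdot|_\rho$, $0\le\rho\le2\rho_1$, be an increasing family of Banach norms, and suppose that $|\cZ v|_\rho\lesssim|v|_{\rho'}/(\rho'-\rho)$. Let $e^{tA}$ be holomorphic and bounded for each of these norms, for small $t$ in a sector. Let $\mathcal F(t,v)$ be holomorphic, with $\mathcal F(t,0)$ bounded. Suppose that, on bounded sets of $|\cdot|_\rho$,
\[
|\mathcal F(t,v)-\mathcal F(t,v')|_\rho\lesssim|\cZ(v-v')|_\rho+\big(1+|\cZ v|_\rho+|\cZ v'|_\rho\big)|v-v'|_\rho .
\]
If $|v_0|_{2\rho_1}<\infty$, then the equation
\[
v=e^{tA}v_0+\int_0^te^{(t-s)A}\mathcal F(s,v(s))\,ds
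\]
has a holomorphic solution for small $t$ in the sector, and $|v|_{\rho_1/2}$ is bounded.
\end{lemma}

\begin{proof}
Let $d=\rho_1-\rho-\lambda|t|$, and use the norm $\sup_{d>0}(|v|_\rho+d^{1/2}|\cZ v|_\rho)$. On a bounded set, $\mathcal F$ is bounded and Lipschitz into the space with norm $\sup d^{1/2}|\cdot|_\rho$. Along a ray,
\[
\int d^{-1/2}|ds|\lesssim\lambda^{-1},\qquad\int d^{-3/2}|ds|\lesssim\lambda^{-1}d(t)^{-1/2}.
\]
The first bound controls the Duhamel integral, and the second controls its derivative $\cZ$. For large $\lambda$ the equation is thus a contraction on a ball of holomorphic functions.
\end{proof}

\subsection{The stationary half-line problem}
\begin{lemma}\label{slab}
Let $K'$ be $K$ or $K-\Pi$, and let $z(\xi)$ satisfy $\re z\ge0$. For $r$ with zero flux, consider
\[
(\xi_3\pt_y+\nu+z)f=K'f+S\quad(y>0),\qquad\cB f=r .
\]
\begin{itemize}
\item[\textup{(a)}] Suppose that $\re z+\nu-K'\ge c\nu$ as quadratic forms, that $\nu^{-1/2}S\in L^2$, and that $|r|_*<\infty$. Then there is a unique solution with $\nu^{1/2}f\in L^2$.
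\item[\textup{(b)}] Let $\varpi=\la by\ra^{3/4}$, with $b\ge0$ small. Uniformly in $b$ and $z$, every $L^2$ solution satisfies
\[
\sup_y\varpi|f|_*\lesssim\mathsf M:=\sup_y\varpi(y)\|f\|_{L^2([y,y+1]\times\R^3)}+\sup_y\varpi|S/\nu|_*+|r|_* .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $K'=0$, we integrate from infinity for $\xi_3<0$, and then from the wall for $\xi_3>0$. The integration kernel is bounded by
\begin{equation}\label{char}
|\xi_3|^{-1}e^{-\nu|y-y'|/|\xi_3|},\qquad\text{where }\nu/|\xi_3|\ge c .
\end{equation}
By \eqref{DG}, the energy estimate holds uniformly when $K'$ is replaced by $sK'$, $0\le s\le1$. The method of continuity gives (a).

For (b) we use the same integral representation. The decay of \eqref{char} absorbs the variation of $\varpi$. The kernel of $K'$ satisfies \eqref{grad}, so $\sup_\xi|K'f|\lesssim\|f\|$. The Cauchy--Schwarz inequality in $y'$ then gives
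\[
\varpi|f|\lesssim(1+|\xi_3|^{-1/2})\,\mathsf M .
\]
This holds first for $\xi_3<0$. It bounds the reflected boundary value by $C\mathsf M\sm$, and so it also holds for $\xi_3>0$. Next, \eqref{grad} implies $\sup_\xi\int|\mathbf k(\xi,\xi')|\,|\xi_3'|^{-1/2}d\xi'<\infty$. Thus $\varpi|K'f|\lesssim\mathsf M$, and the representation gives $\varpi|f|\lesssim\mathsf M$.

Finally, let $e_A=\min\{e^{|\xi|^2/8},A\}$. Then $e_A(\xi)/e_A(\xi')\le1+e^{(|\xi|^2-|\xi'|^2)/8}$. Using \eqref{grad} for $|\xi|>R$, and the previous bound for $|\xi|\le R$, we obtain
\[
\sup\varpi e_A|f|\le C_R\mathsf M+CR^{-1}\sup\varpi e_A|f| .
\]
We take $R$ large and let $A\to\infty$.
\end{proof}

\end{document}
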